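\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,framed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\BSC}{\mathsf{BSC}}
\newcommand{\Cint}{C_{\mathrm{int}}}
\newcommand{\Df}{\mathsf{D}}

\title{The Interactive Capacity of the Low-Noise Binary Channel\\ Is Exactly Half Its Shannon Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The interactive capacity of a noisy channel is the best rate at which every two-party protocol can be simulated over it, when both the protocol and the simulation have a fixed speaking order. For the binary symmetric channel with small noise rate $\eps$, it was known to lie between $\frac12-O(\sqrt\eps)$ and $1-\Omega(\sqrt{h(\eps)})$, where $h$ is the binary entropy.

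We determine it exactly. For all sufficiently small $\eps>0$, the interactive capacity is $\frac12(1-h(\eps))$, half the Shannon capacity. The upper bound holds at every noise rate, so any amount of noise costs a factor of two. The matching scheme applies even to protocols whose speaking order depends on the transcript. It wastes less than half a bit per message on average, however long the message is.
\end{abstract}

\section{Introduction}

Shannon~\cite{Sha48} found the exact cost of protecting a message from random noise. Over the channel $\BSC_\eps$, which flips each bit independently with probability $\eps$, the best rate is
\[ C=1-h(\eps). \]
Schulman~\cite{Sch92,Sch96} showed that a conversation can also be protected at a constant rate. We now know how much noise a conversation can survive. Against an adversary on the binary channel the threshold is $\frac16$~\cite{EGH16,GZ22a}, and Gupta and Zhang~\cite{GZ22b} reach it efficiently with positive rate. The analogue of Shannon's formula has remained unknown:
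\begin{center}
\emph{What is the largest rate at which every protocol can be simulated over $\BSC_\eps$?}
\end{center}
This rate is the \emph{interactive capacity} $\Cint(\eps)$ studied by Kol and Raz~\cite{KR13}. The noiseless protocol has an arbitrary fixed speaking order. The simulation also has a fixed length and speaking order, which may be tailored to the protocol.

Kol and Raz proved that $\Cint(\eps)\le 1-\Omega(\sqrt{h(\eps)})$. Haeupler~\cite{Hae14} simulated \emph{alternating} protocols at rate $1-O(\sqrt\eps)$. Padding a general protocol until it alternates at most doubles its length, so $\Cint(\eps)\ge\frac12-O(\sqrt\eps)$. Haeupler conjectured that irregular speaking orders force a constant loss, however small the noise. Efremenko, Kol, Paramonov and Saxena~\cite{EKPS23} proved this over large alphabets. Their result leaves open both the binary case and the right constant.

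We give an exact formula. To our knowledge, it is the first for the interactive capacity of a noisy channel. Figure~\ref{fig} compares it with earlier bounds.

\begin{theorem}\label{thm:main}
There is an $\eps_0>0$ such that $\Cint(\eps)=\frac12(1-h(\eps))$ for all $0<\eps\le\eps_0$.
\end{theorem}

\begin{figure}[h]
\centering
\begin{tabular}{|c|c|c|}
\hline
Work & Alphabet & Interactive capacity for small $\eps>0$\\ \hline
\cite{Sch92} & binary & $\ge\Omega(1)$\\
\cite{KR13} & binary & $\le 1-\Omega(\sqrt{h(\eps)})$\\
\cite{Hae14}, with padding & binary & $\ge 1/2-O(\sqrt\eps)$\\
\cite{EKPS23} & large & $\le 1-\Omega(1)$\\
This work & binary & $=(1-h(\eps))/2$\\ \hline
\end{tabular}
\caption{Bounds on the interactive capacity.}\label{fig}
\end{figure}

Since $\Cint(0)=1$, the capacity jumps at zero noise. Coding schemes, including that of~\cite{GZ22b}, usually begin by paying a factor of two to make the protocol alternate. Theorem~\ref{thm:main} says that this factor is unavoidable, and that at low noise it is the whole price of interaction. Each half of the theorem holds in a stronger form.

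\begin{theorem}[Converse]\label{thm:conv}
Let $0<\eps<\frac12$ and $\theta>0$. For all large $n$ there is a protocol of length $n$, with a fixed speaking order, such that every scheme for it of length at most $n/(C/2+\theta)$ succeeds with probability at most $\theta$ on some input.
\end{theorem}

\begin{theorem}[Coding scheme]\label{thm:scheme}
Let $0<\eps\le\eps_0$. Every protocol of length $n$, even one whose speaking order depends on the transcript, has an alternating scheme of length $\lceil 2n/C+n^{3/4}\rceil$ that succeeds with probability $1-o(1)$ on every input.
\end{theorem}

These are statements about communication only. The scheme uses shared randomness and is not computationally efficient, and we do not optimize $\eps_0$.

\subsection{Related Work}

\paragraph{Rates in interactive coding.}
The closest results are~\cite{KR13,EKPS23}. Like us, they use pointer chasing as the hard problem. The intuition that a fixed schedule stops fitting the protocol after a delay is from~\cite{Hae14}. Our converse proves the binary form of his conjecture for memoryless noise, for a suitable irregular order, with the optimal constant. It does not address his variant with a single error.

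Ben-Yishai, Kim, Ordentlich and Shayevitz~\cite{BKOS19} achieve an explicit constant fraction of the Shannon capacity at all noise rates. Rates near $1$ are possible for alternating protocols~\cite{KR13,Hae14,CS20}, or when the simulation chooses its speakers adaptively~\cite{Hae14,HV17}. Those models define different capacities, which we do not study. See~\cite{Gel17} for a survey.

\paragraph{Techniques.}
The converse borrows three ideas from codes for deletions: words that oscillate at widely separated frequencies~\cite{BGH17}, strings with no large self-matching~\cite{HS17}, and the list-decoding property of such strings~\cite{HSS18}. The scheme uses variable-length coding by information density~\cite{PPV11}, posterior matching~\cite{Hor63,SF11}, and rewinding at many scales~\cite{Sch92,KR13}. Its last rounding step is a randomized version of Gallager's bound on the redundancy of Huffman codes~\cite{Gal78}.

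\section{Technical Overview}

\subsection{Why Half the Rate Is Lost}

Our hard protocol switches between blocks in which Alice sends almost every bit and blocks in which Bob does. During one of Alice's blocks, Bob's slots are nearly useless. A schedule that ignores the blocks therefore has rate at most $C/2$. To do better, the schedule must oscillate at the same frequency as the protocol.

We let this frequency change irregularly along the protocol. Each part of the schedule can oscillate at only boundedly many frequencies. It follows that there is room for only boundedly many disjoint \emph{lanes}, meaning alignments of the schedule with the protocol along which progress is fast.

Now the channel occasionally blocks all communication for a while, and the parties fall behind their lane. To rejoin it, they need a second lane that runs behind the first. A much longer outage needs a third lane, and so on. Outages of every constant length occur, so the schedule runs out of lanes.

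\subsection{Why Nothing More Is Lost}

Let the slots alternate. Without noise, a $k$-bit message takes $2k-1$ slots before the reply can begin. Our budget for it is $2k/C$. So we may waste half a bit per message beyond the Shannon limit. The listener's slots are free, and provide noisy feedback. The difficulty is that half a bit must suffice for every $k$.

The speaker sends random hash bits of her message. These waste almost nothing while the listener's uncertainty is large. When it becomes small, she finishes with a prefix code, at an average cost of $0.2$ bits. The listener cannot tell when to switch, since he does not see the noise. The speaker therefore signals the size of the remaining uncertainty by biasing a few hash bits. The biases average to zero from his point of view, so this signal is almost free.

\subsection{Recovering from Errors}

The procedure above fails with a small constant probability per message. We cannot reserve any fixed fraction of the speaker's slots for checks. Instead, the listener sends hashes of his history at random times, and the speaker answers only to object. Even false alarms at a tiny constant rate would be too expensive. Each type of check is therefore switched off far from the ends of a message, where the failures it looks for cannot occur.

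\section{Preliminaries}

\paragraph{Notation.}
Logarithms are binary, and $W(y|x)$ denotes the transition probabilities of $\BSC_\eps$. The \emph{deficiency} of a random variable $X$ on a finite set $\mathcal X$ is $\Df(X)=\log|\mathcal X|-H(X)$. It is superadditive, and conditioning on $U$ raises it by $I(X;U)$ on average. An event of uniform measure at most $2^{-k}$ has probability at most $(\Df(X)+1)/k$.

We use the following maximal inequality~\cite{Cho60}. If $(M_k)$ is a martingale with $M_0=0$ and $0<c_1\le c_2\le\cdots$, then
\begin{equation}\label{eq:max}
\Pr[\exists k: |M_k|\ge c_k]\le\sum_k \E(M_k-M_{k-1})^2/c_k^2 .
\end{equation}

\begin{definition}[Protocols and schemes]
A \emph{protocol} of length $n$ is a complete binary tree of depth $n$ in which Alice or Bob owns each internal node. A party's input selects a child of each node it owns. The resulting path is the \emph{transcript}. The speaking order is \emph{fixed} if the owner depends only on the depth.

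A \emph{scheme} of length $N$ for the protocol has $N$ slots, each assigned in advance to one party. That party sends one bit over $\BSC_\eps$. The parties may use shared and private randomness. The scheme \emph{succeeds} if both output the transcript.
\end{definition}

\begin{definition}[Interactive capacity]
$\Cint(\eps)$ is the supremum of all $R$ with the following property. For every $\delta>0$ and all large $n$, every protocol of length $n$ with a fixed speaking order has a scheme of length at most $n/R$ that succeeds with probability at least $1-\delta$ on every input.
\end{definition}

\section{The Converse}

Fix $\eps$ and a small $\theta>0$, and put $v=C/2$. We show that schemes of length at most $n/(v+2\theta)$ succeed with probability at most $2\theta$, which proves Theorem~\ref{thm:conv}. Constants in $O(\cdot)$ depend only on $\eps$ unless subscripts say otherwise.

We choose an integer $Q$ large in terms of $\eps,\theta$, and set $\eta=1/Q$ and $r=Q^2$. Lemma~\ref{lem:window} then supplies $m_0$ and $m$, and Lemma~\ref{lem:speed} supplies $\gamma>0$. Finally, fix an integer $K>(e/\gamma)^2$ and let $n$ be large.

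\subsection{The Hard Protocol}

The protocol is a sequence of \emph{levels} of $Q$ bits. In an $A$-level, Alice sends $Q-1$ bits and then Bob sends one. In a $B$-level, Alice sends one bit and then Bob sends $Q-1$. A \emph{node} is a transcript of complete levels. The inputs $X$ and $Y$ label each node with the strings that Alice and Bob send in the next level. All labels are uniform and independent.

Put $m_f=Q^{2(f-1)}m$, $k_f=Qm_f$ and $L=2Qm_{K+1}$. A \emph{segment of frequency} $f\in[K]$ has $L$ bits. It alternates between $k_f$-bit blocks of $A$-levels and $k_f$-bit blocks of $B$-levels. The protocol has $s=\lfloor n/L\rfloor$ segments, of frequencies $\sigma_0,\dots,\sigma_{s-1}$, followed by dummy bits.

A \emph{self-matching} of $\sigma$ is a list of pairs $(i,i')$, strictly increasing in both coordinates, with $i\ne i'$ and $\sigma_i=\sigma_{i'}$. We choose $\sigma$ with no self-matching of size $\ell=\lceil\gamma s\rceil$. Such a string exists. Indeed, an increasing partial map without fixed points has no cycles, so a random $\sigma$ fails with probability at most $\binom s\ell^2K^{-\ell}<1$.

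\subsection{Measuring Progress}

Fix a scheme and its shared randomness. We give the parties a slightly better channel, which erases each bit with a small probability $\eps'>0$ and otherwise flips it with probability $\eps''$, where $\eps'/2+(1-\eps')\eps''=\eps$. They recover $\BSC_\eps$ by replacing erasures with random bits. Choose $\eps'$ so that the new capacity is at most $C+\eta$.

An observer sees every \emph{received} symbol. We also reveal to him a growing prefix of the true transcript, which ends at the \emph{current node}. Given his history, Alice's input and coins are independent of Bob's. This holds because the likelihood of each received symbol involves only its sender's private data, and a revealed level imposes separate conditions on $X$ and $Y$.

Let $a$ and $b$ be the deficiencies, given the history, of $X$ and $Y$ restricted to the subtree at the current node. After every $m_0$ slots we apply one rule: \emph{while $\max(a,b)>\frac12$, reveal the next level.}

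\begin{lemma}\label{lem:reveal}
Suppose the rule starts with deficiencies $a,b$ and reveals $N_A$ bits of Alice and $N_B$ bits of Bob. Then
\[ \E N_A\le \frac a{1-\eta}+O_\eta(\log(2+a+b)), \]
and symmetrically for Bob. Moreover, $\E(N_A+N_B)^2=O_\eta(ab+a+b)$.
\end{lemma}

\begin{proof}
Consider one step. Let the labels at the current node have laws $p_A,p_B$, deficiencies $\alpha,\beta$, and largest probabilities $P_A,P_B$. Let $a_{xy},b_{xy}$ be the new deficiencies if the labels are $x,y$. By independence, $a_{xy}$ is the deficiency of $X$ below the child $(x,y)$ given only that Alice's label is $x$. The chain rule and superadditivity give
\[ \sum_{x,y}p_A(x)a_{xy}\le a-\alpha,\qquad \sum_{x,y}p_B(y)b_{xy}\le b-\beta. \]
Hence the new values $a',b'$ satisfy
\begin{equation}\label{eq:step}
\E a'\le P_B(a-\alpha),\qquad \E b'\le P_A(b-\beta),\qquad \E a'b'\le(a-\alpha)(b-\beta).
\end{equation}

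Choose $c=c(\eta)\in(0,\frac12)$ so that a label with largest probability at least $1-c$ has entropy at most $\eta$. Call the step \emph{sharp} if $P_A,P_B\ge1-c$. In a sharp step, $\alpha$ is at least $1-\eta$ times the length of Alice's label. By~\eqref{eq:step}, sharp steps reveal at most $a/(1-\eta)$ of her bits in expectation.

In any other step, some party has deficiency above $\frac12$ while the other party's label has largest probability below $1-c$. This is clear if $a,b>\frac12$. If, say, $b\le\frac12<a$, it holds because Bob's label has entropy at least $\frac12$. By~\eqref{eq:step} and concavity, $\log(1+a)+\log(1+b)$ falls by at least $c/3$ in expectation in such a step, and it does not rise in expectation in a sharp one. This bounds the expected number of such steps and proves the first claim.

The same bounds show that, from any state, the expected number of remaining steps is $O_\eta(a+b)$. Also $\alpha+1-P_A\ge c$ and $\beta+1-P_B\ge c$. So~\eqref{eq:step} shows that $ab+a+b$ falls in expectation by at least
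\[ (\beta+1-P_B)(a-\alpha)+(\alpha+1-P_A)(b-\beta)+\alpha+\beta\ \ge\ c(a+b). \]
Let $T$ be the number of steps and $a_i,b_i$ the deficiencies after $i$ steps. Then
\[ \E T^2\le2\,\E\sum_{i<T}(T-i)=O_\eta\Big(\E\sum_{i<T}(a_i+b_i)\Big)=O_\eta(ab+a+b).\qedhere \]
\end{proof}

A \emph{$k$-window} is an interval of $k$ slots that ends at a multiple of $k$.

\begin{lemma}\label{lem:window}
There are $m_0$ and a multiple $m$ of $m_0$ with the following property. In an $m$-window in which Alice has a fraction $\rho$ of the slots, the numbers of revealed bits of Alice and Bob are at most
\[ (C\rho+O(\eta))m+\zeta\qquad\text{and}\qquad(C(1-\rho)+O(\eta))m+\zeta, \]
where $\zeta\ge0$ and $\E\zeta^2\le\eta^2m^2$ given any history before the window.
\end{lemma}

\begin{proof}
An $m_0$-window starts with $a,b\le\frac12$. Each of Alice's slots raises $\E a$ by at most $C+\eta$. Bob's slots do not raise it, by independence. For large $m_0$, Lemma~\ref{lem:reveal} and concavity bound $\E N_A$ by $C$ times her number of slots, plus $O(\eta m_0)$. The same holds for Bob.

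A received word $u$ has probability $f(u)g(u)$, where $f$ and $g$ are the average likelihoods of Alice's and Bob's slots. For Alice's data, observing $u$ is equivalent to conditioning on an auxiliary event of probability $f(u)$. The indicator of that event carries at most one bit, so $f(u)a(u)\le\frac32$. Likewise $g(u)b(u)\le\frac32$. Hence $\E ab\le\frac94\cdot3^{m_0}$, and $N_A,N_B$ have second moments $O_{\eta,m_0}(1)$.

Sum the deviations of $N_A$ from their conditional means over the $m$-window, and do the same for $N_B$. Let $\zeta$ be the sum of the two absolute values. Then $\E\zeta^2=O_{\eta,m_0}(m)$, which is at most $\eta^2m^2$ for large $m$.
\end{proof}

For longer windows, $\zeta$ denotes the sum over their $m$-windows. We take $\eta$ small enough that a $k$-window reveals at most $(1-\Omega(1))k+2\zeta$ bits in total.

\subsection{Fast Progress Requires the Right Frequency}

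Call an $L$-window an \emph{epoch}. Pad the scheme with idle slots to $J=\lfloor(s-1)/(v+\theta)\rfloor$ epochs, so that $s\le J\le s/v$. Let $x_jL$ be the number of bits revealed before epoch $j$, with $x_0=0$.

Let $\rho_f(t)$ be Alice's share of the $m_f$-window containing slot $t$. On an epoch, the functions $\rho_f-\rho_{f+1}$ are orthogonal, and their mean squares sum to at most $1$. So the set
\[ \tau_j=\{f\in[K]:\text{ the average of }|\rho_f-\rho_{f+1}|\text{ on epoch $j$ exceeds }\eta\} \]
has at most $r$ elements. A \emph{hit} is a pair $(j,i)$ with $\sigma_i\in\tau_j$. Hits depend only on the two speaking orders. Epoch $j$ is \emph{matched} if $(j,\lfloor x_j\rfloor)$ or $(j,\lfloor x_j\rfloor+1)$ is a hit. We call the first such pair \emph{its hit}.

\begin{lemma}\label{lem:epoch}
There are $u_j\ge0$, determined by the end of epoch $j$ and with $\E u_j^2=O(\eta^2)$ given any earlier history, such that $x_{j+1}-x_j\le1+u_j$ always, and $x_{j+1}-x_j\le v+u_j$ if epoch $j$ is unmatched.
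\end{lemma}

\begin{proof}
We take $u_j=O(\eta+\zeta/L)$. The first bound is immediate. If the epoch reveals more than $L$ bits, then $\zeta=\Omega(L)$ and the second bound holds too. So assume that it is unmatched and reveals at most $L$ bits. These bits lie in at most two segments, whose frequencies are outside $\tau_j$.

Consider an $m_{f+1}$-window that reveals $R$ bits, all in one segment of frequency $f$. Let $\rho$ be Alice's share of this window. Give weight $1-\rho$ to bits in $A$-blocks and weight $\rho$ to bits in $B$-blocks. The revealed weight is at least $R/2-k_f$.

An $m_f$-subwindow whose bits stay within one block reveals weight at most
\[ \big(C\rho(1-\rho)+|\rho_f-\rho|+O(\eta)\big)m_f+2\zeta, \]
by Lemma~\ref{lem:window}. At most $R/k_f+1$ subwindows cross a block boundary, and each reveals at most $m_f+2\zeta$ bits. Since $\rho(1-\rho)\le\frac14$ and $m_f/k_f=k_f/m_{f+1}=\eta$, we get
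\[ R\le(v+O(\eta))m_{f+1}+2\sum_t|\rho_f(t)-\rho_{f+1}(t)|+O(\zeta), \]
where $t$ ranges over the window.

At most one $m_{K+1}$-window of the epoch crosses a segment boundary, and it reveals at most $\eta L+2\zeta$ bits. Sum the last inequality over the rest of the epoch. For each of the two frequencies, the sums over $t$ total at most $\eta L$.
\end{proof}

\subsection{The Schedule Runs Out of Lanes}

A \emph{lane} is a set of hits that is strictly increasing in both coordinates.

\begin{lemma}\label{lem:lanes}
If $\gamma\le\kappa^2v/(2r)$, then disjoint lanes of size at least $\kappa s$ contain at most $2rs/v$ hits in total.
\end{lemma}

\begin{proof}
Suppose there are $R$ lanes with $H\ge R\kappa s$ hits in total. Give the hit $(j,i)$ the type $(j,\sigma_i)$. There are at most $rs/v$ types. So at least $H^2v/(rs)-H$ ordered pairs of distinct hits share a type. The two hits of such a pair lie in different lanes. For each ordered pair of lanes, these pairs give a self-matching of $\sigma$. Hence
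\[ H^2v/(rs)-H\le R^2\gamma s\le H^2v/(2rs).\qedhere \]
\end{proof}

\begin{lemma}\label{lem:speed}
If $\gamma$ is small enough in terms of $\eps,\theta,r$, then $\Pr[x_J\ge(v+\theta)J]\le\theta$ for all large $s$.
\end{lemma}

\begin{proof}
Suppose not. Put
\[ \kappa_1=\frac{\theta v}{24},\qquad \kappa_2=\frac{\theta^2\kappa_1^2v}{8r},\qquad \kappa_3=\frac{\theta\kappa_2}{32},\qquad \gamma=\frac{\kappa_3^2v}{2r}. \]

\emph{Step 1: a reference trajectory.} Call epoch $j$ a \emph{launch} if it is matched and
\begin{equation}\label{eq:launch}
x_{j'}-x_j\ge(v+\theta/2)(j'-j)\qquad\text{for all }j<j'\le J.
\end{equation}
By Markov's inequality, with probability at least $\theta/2$ we have both $x_J\ge(v+\theta)J$ and $\sum u_j\le\theta J/4$. On this event, $z_j=x_j-\sum_{i<j}u_i-(v+\theta/2)j$ rises from $0$ to at least $\theta J/4$, by at most $1$ per step. For each integer $0\le k<\theta J/4$, the last $j$ with $z_j\le k$ is a launch, and these epochs are distinct. Keeping every $\lceil2/v\rceil$-th launch and taking its hit gives a lane of size at least $2\kappa_1s$.

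Let $\mathcal U$ be the union of a maximal family of disjoint lanes of size at least $\kappa_1s$. Then $|\mathcal U|\le2rs/v$ by Lemma~\ref{lem:lanes}. By maximality, the lane just found has at least $\kappa_1s$ hits in $\mathcal U$. Let $g(c)$ be the probability that $c$ is the hit of a launch. Then $\sum_{c\in\mathcal U}g(c)\ge\theta\kappa_1s/2$, so $\sum_c g(c)^2\ge\kappa_2s$ by Cauchy--Schwarz. This last sum is the expected number of such hits shared by two independent runs. We can therefore fix a trajectory $x^*$, with set of launches $G$, such that
\[ \sum_{j\in G}\Pr\big[|x_j-x^*_j|\le2\big]\ge\kappa_2s. \]
Say that a run \emph{visits} at $j$ if $j\in G$ and $|x_j-x^*_j|\le2$.

\emph{Step 2: runs return after outages.} Fix a constant $\Lambda\ge10$ and an integer $b$ with $vb\ge\Lambda+3$. An \emph{outage at $j$} means that all slots of epochs $j,\dots,j+b-1$ are erased; add idle epochs at the end if needed. Given the past, it has a probability $p>0$ that does not depend on $s$. It gives the observer no information, so it forces $x_{j+b}=x_j$.

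Fix $T>b$, and call a visit in $(j+b,j+T]$ a \emph{return} for $j$. In any run, at most $(b+1)(J/T+1)$ visits have no return. Thus
\[ \sum_{j\in G}\Pr[\text{visit at }j]\cdot p\cdot\Pr[\text{no return}\mid\text{visit and outage at }j]\le(b+1)(J/T+1). \]
Choose the constant $T$ so that the right side is at most $p\kappa_2s/8$ for large $s$. Call $j\in G$ \emph{usable} if a visit at $j$ has positive probability, the conditional probability of a return is at least $\frac12$, and $x^*_{\min(j+T,J)}-x^*_j\le4T/\kappa_2$. Epochs that fail the second condition have total visit probability at most $\kappa_2s/4$. At most $\kappa_2s/4$ epochs fail the third, since those differences sum to at most $Ts$. So at least $\kappa_2s/2$ epochs are usable.

\emph{Step 3: returns form a new lane.} Let $j$ be usable, and condition on a visit and an outage at $j$. The conditional means of the later $u_i$ are at most $\theta/8$. By~\eqref{eq:max}, with probability greater than $\frac12$,
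\[ \sum_{j+b\le i<j'}u_i\le\frac\theta4(j'-j)\qquad\text{for all }j'>j+b. \]
Fix a run that satisfies this and returns. By~\eqref{eq:launch}, its lag $x^*-x$ exceeds $\Lambda$ at time $j+b$. Let $j'\le j+T$ be the first later time at which the lag is at most $\Lambda$. Then
\[ x_{j'}-x_{j+b}\ge(v+\theta/2)(j'-j)-\Lambda-2\ge v(j'-j-b)+\tfrac\theta2(j'-j). \]
By Lemma~\ref{lem:epoch}, the sum of $\min(x_{i+1}-x_i,1)$ over the matched epochs $i\in[j+b,j')$ is at least $\frac\theta4(j'-j)$. Epochs with a given value of $\lfloor x_i\rfloor$ contribute at most $2$ to this sum. Keep one epoch for each value, and then keep only the values of the more common parity. Their hits form a lane of size at least $\frac\theta{16}(j'-j)$. Each hit $(k,i)$ in it satisfies
\begin{equation}\label{eq:band}
\Lambda-1<x^*_k-i<4T/\kappa_2+3,
\end{equation}
and also $x^*_j-3<i<x^*_{j'}-9$.

Do this for the first usable $j$, then for the first usable epoch at or after $j'$, and so on. The intervals $[j,j')$ cover all usable epochs. By the last pair of inequalities, their lanes concatenate to a single lane. It has size at least $\kappa_3s$ and satisfies~\eqref{eq:band}.

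Now repeat Steps 2 and 3 with $4T/\kappa_2+10$ in place of $\Lambda$. By~\eqref{eq:band}, the new lane is disjoint from the earlier ones. For large $s$ we can repeat more than $2r/(v\kappa_3)$ times, which contradicts Lemma~\ref{lem:lanes}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
By Lemma~\ref{lem:speed}, with probability at least $1-\theta$ we have $x_J<s-1$. In that case at least $L/Q$ levels are unrevealed, and Bob's deficiency is at most $\frac12$. Given the history, Alice's output is independent of $Y$. It agrees with Bob's labels on those levels with probability at most $3Q/(2L)\le\theta$.
\end{proof}

\section{Transferring One Message}

We turn to Theorem~\ref{thm:scheme}. Let $d_0$ be a large absolute constant, and let $\lambda_0$ be the least power of two above $100d_0^2$. We take $\eps_0\le10^{-4}$ small in terms of $d_0$. From here on, constants in $O(\cdot)$ and $\Omega(\cdot)$ are independent of $d_0$ and $\eps$ unless subscripts say otherwise. Every random choice uses fresh shared randomness, indexed by the current slot.

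\subsection{Definitions}

A \emph{message} is a maximal run of bits sent by one party. Extend the protocol forever by alternating one-bit dummy messages. At a node $v$ where a message starts, the possible messages form a finite prefix-free set known to both parties. The \emph{speaker} (she) knows the true message $M$, and the \emph{listener} (he) must learn it.

The slots alternate between the parties. A \emph{step} is one slot of the speaker and the following slot of the listener. Every second slot of each party is designated \emph{spare}. The speaker uses all her slots. The listener leaves his spare slots for Section~\ref{sec:full}.

A party \emph{hears} a string of length $\ell$ if it receives a word within distance $\ell/10$ of it. A transmitted string is heard except with probability $2^{-\Omega(\ell)}$. A uniform string that is independent of the received word is heard with probability at most $2^{-\ell/2}$.

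The \emph{information} of a step in which the speaker sends $x$ and the listener receives $y$ is $\log 2W(y|x)$. It is at most $1$, and its mean given the past is $C$. A noise pattern on $b$ steps is \emph{light} if their total information $I$ is at least $0.9b$. Each light pattern has probability at least $2^{-b/10}$, so there are at most $2^{b/10}$ of them. Moreover,
\[ \Pr[I<0.9b]\le2^{0.45b}\,\E2^{-I/2}=\big(2^{-0.05}(\sqrt{1-\eps}+\sqrt\eps)\big)^b\le0.98^b. \]

\begin{definition}[Checkpoints]
A \emph{fresh checkpoint} is a node $v$ where a message starts. Its \emph{scale} is $d_0$ and its \emph{progress} is $|v|$. It is \emph{valid} if $v$ is on the true transcript.

A \emph{weighted checkpoint} $(v,w,d)$ also has nonnegative weights $w$ on the possible messages and a real scale $d\ge d_0$. It is valid if $v$ is valid, $\sum_mw(m)\le1$, $\max_mw(m)\le2^{-d}$ and $w(M)>0$. Its progress is $|v|+|M|-\Delta$, where $\Delta=\log(1/w(M))$.
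\end{definition}

Each party keeps a \emph{record}, which is a list of \emph{entries}. An entry contains a checkpoint, its time of creation, and the party's version of all the received bits used so far in the current attempt.

\subsection{The Transfer Protocol}

Each party computes with its own version of the bits that the listener received.

\begin{framed}
\noindent\textbf{Protocol 1: One attempt, starting from a checkpoint.}

\medskip\noindent\textbf{Opening} (only from a fresh checkpoint $v$). Draw $c$ uniformly from $[100d_0^2]$. The speaker sends the first $\min(c,|M|)$ bits of $M$ uncoded. If this is all of $M$, both append the fresh checkpoint $vM$ and stop. Otherwise, each message $m$ extending these bits gets weight $2^{-\max(|m|-c,\,d_0)}$, the others get $0$, and both append $(v,w,d_0)$.

\medskip\noindent\textbf{Stage} (repeated while $d\ge d_0$). A stage has $b=\lfloor d/10\rfloor$ steps and starts from weights $w$. Put $m$ in class $1$ if $w(m)\le2^{-3d}$, and in class $0$ otherwise. Let $\mu_i$ be $d^{-2}$ plus the weight of class $i$, and set $q_i=\mu_i/(\mu_0+\mu_1)$.
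\begin{enumerate}
\item \emph{Data.} In each step, every $m$ is assigned an independent bit $x(m)$, and the speaker sends $x(M)$. These bits are uniform, except in queries.
\item \emph{Feedback.} In the first half of the stage, the listener sends a uniformly random codeword for the string he received in the preceding stage of this attempt, if there was one. The speaker finds the light noise pattern for which she hears the corresponding codeword. She can then compute $w$.
\item \emph{Queries.} Divide the second half into groups of $\lfloor\sqrt d\rfloor$ steps, ignoring any remainder. The first step of each group is a query. Let $i$ be a class with $q_i\le\frac12$. Messages in class $i$ are assigned $1$, and the others are assigned $1$ with probability $(\frac12-q_i)/(1-q_i)$. The listener repeats his received bit $y$ for the rest of the group, and the speaker takes the majority. Each $q_j$ is multiplied by $2\Pr[y\mid\text{class }j]$.
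\item \emph{Update.} Both append the checkpoint $(v,w,d)$ from the \emph{start} of the stage. The class with larger $q_i$ wins, with ties going to class $0$. Messages of the other class get weight $0$. Messages of the winning class get weight
\[ \frac{w(m)}{1+1/d}\prod_{t=1}^b2W(y_t|x_t(m)). \]
The new scale is $2d$ if class $1$ wins, and $0.9d$ otherwise.
\end{enumerate}

\noindent\textbf{Closing} (once $d<d_0$). The speaker computes $w$ on the assumption that the last stage was noiseless. For each $m$ with $w(m)\ge2^{-4d_0}$, independently round $\log(1/w(m))+0.2$ to an adjacent integer $\ell(m)$, preserving the mean. The speaker sends the word for $M$ in a canonical prefix code with these lengths. On reaching the end of a codeword, each party appends the corresponding fresh checkpoint and stops.

\medskip\noindent\textbf{Giving up.} The speaker gives up if the feedback does not decode uniquely, if she computes an invalid checkpoint, if her class loses, or if the closing code does not exist or omits $M$. She then immediately appends her last checkpoint again, signed with her name, and stops. A party that cannot continue sends zeros.
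\end{framed}

\subsection{Analysis}

Suppose both parties start an attempt together from a valid checkpoint, with equal records. We follow it until it finishes or their records first differ.

Every common entry has a valid checkpoint, because the speaker did not give up. If the entries for a stage agree, then her class won and all earlier stages had light noise.

\begin{lemma}\label{lem:scales}
For each $D$, the attempt has $O(1)$ stages with scale in $[D,2D]$.
\end{lemma}

\begin{proof}
Ignore the last two stages. Every other stage has $\Delta\ge d$ and lowers $\Delta$ by at least $0.9b-\log(1+1/d)\ge d/20$. The scale doubles until the first stage with $\Delta<3d$. From then on $d\le\Delta\le4d$, by induction. So each further stage multiplies $\Delta$ by at most $79/80$.
\end{proof}

\begin{lemma}\label{lem:fail}
Let $D=2^id_0$ with $i\ge0$. The probability that the records come to differ while the last common entry has scale in $[D,2D)$ is at most $2^{-\Omega(\sqrt D)}$, plus $O(\eps d_0^2)$ if $i=0$.
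\end{lemma}

\begin{proof}
We bound four bad events for a stage of scale $d$, given its past.

\emph{Its noise is not light.} This has probability $2^{-\Omega(d)}$.

\emph{The speaker decodes wrongly, although the preceding stage was light.} The preceding stage had scale at most $d/0.9$, so there are at most $2^{(b+1)/9}$ light patterns. The feedback codeword has length $b/4-O(1)$, so each wrong one is heard with probability $O(2^{-b/8})$. Each majority is wrong with probability $2^{-\Omega(\sqrt d)}$.

\emph{The speaker's class loses, although the checkpoint is valid and she decodes correctly.} Suppose first that her class were drawn from the initial $q$. Then each query output is uniform, and $q$ is the posterior law of the class. The smaller of $q_0,q_1$ is multiplied by $2(1-\eps)$ or by $2\eps$, with equal probability. So each query multiplies $\E\sqrt{\min(q_0,q_1)}$ by at most $(\sqrt{1-\eps}+\sqrt\eps)/\sqrt2\le\frac34$. The error probability is the final value of $\E\min(q_0,q_1)$, which is $2^{-\Omega(\sqrt d)}$. Conditioning on her actual class raises this by a factor of at most $2d^2$.

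\emph{The new weights are too large, although the checkpoint is valid.} A weight grows by a factor of at most $2^b$. So a surviving weight is at most $2^{-2d}$ in class $1$ and at most $2^{-0.9d}$ in class $0$, as required. For the total, condition on the bits assigned to $M$ and on the received bits. The other messages still have independent assignments. Let $q'$ be the final value of $q$. For $m\ne M$ in class $i$, the product $\prod_t2W(y_t|x_t(m))$ has mean $q'_i/q_i$. Before the division by $1+1/d$, these messages therefore have expected total weight at most
\[ \sum_i\mu_iq_i'/q_i=\mu_0+\mu_1\le1+2d^{-2}. \]
Each term, including that of $M$, is at most $2^{-0.9d}$. By Chebyshev's inequality, the total exceeds $1+1/d$ with probability $2^{-\Omega(d)}$.

It remains to consider the opening and closing. By Lemma~\ref{lem:scales}, they and the stages of scale below $2d_0$ occupy $O(d_0^2)$ slots. All of these are noiseless except with probability $O(\eps d_0^2)$. If no bad event occurred, then at the closing $w(M)\ge2^{-4d_0}$, and all weights are at most $2^{-0.9d_0}$. Also,
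\[ \E2^{-\ell(m)}\le w(m)\cdot2^{-0.2}\max_{0\le f\le1}2^f(1-f/2)<0.93\,w(m). \]
By Chebyshev's inequality, the lengths satisfy Kraft's inequality except with probability $2^{-\Omega(d_0)}$.

The first differing entry must be caused by one of these events, in its own part of the attempt or in the preceding stage. A union bound using Lemma~\ref{lem:scales} finishes the proof.
\end{proof}

\section{A Scheme of Rate $C/2$}\label{sec:full}

\subsection{The Protocol}

Each entry now also has a \emph{stamp}. This is its creation time, except where stated below. Both records begin with the root, stamped $-\infty$. The \emph{length} of a time interval is its number of slots.

Using shared randomness, divide time into independent pieces. For each \emph{level} $\lambda\in\{\lambda_0,2\lambda_0,4\lambda_0,\dots\}$, a piece is a \emph{session} of level $\lambda$ and length $12\log^2\lambda$ with probability $\lambda^{-10}$. With the remaining probability it is a single slot. Each session comes with independent uniform strings of length $\log^2\lambda$: a \emph{beacon} for each party, a \emph{tag} for each possible record, and a \emph{siren}.

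\begin{framed}
\noindent\textbf{Protocol 2: The full scheme.}

\medskip\noindent Each party runs Protocol 1. When it completes a message, it starts an attempt for the next message in the very next slot.

\medskip\noindent Suppose a session of level $\lambda$ starts at time $t$. A party's \emph{old record} consists of its entries stamped before $t-\lambda$. Let $e_1$ be the last of them, and let $e_2$ be its last entry stamped before $t-\lambda^{20}$.
\begin{enumerate}
\item If $e_2$ has scale above $1000\lambda^{20}$, the party \emph{ignores} the session.
\item Otherwise it takes part. If $e_1$ has scale at most $1000\lambda$, the session is \emph{blocking} and the party abandons its attempt. If not, the attempt continues alongside the session.
\item The party is the \emph{checker} if it is the speaker at $e_1$, and the \emph{prover} otherwise. The strings below are sent in spare slots, and take priority over the attempt.
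\item A prover sends its beacon in the first third of the session, and the tag of its old record in the second third. It \emph{alarms} if it hears the other party's beacon in the first third or the siren in the last third.
\item A checker alarms unless it hears the tag of its own old record in the second third. If it alarms, it sends the siren in the last third.
\item A party that alarms abandons its attempt at once, but finishes its role. At the end of the session it deletes all entries after $e_2$ and \emph{restarts}: it appends a new entry with its last remaining checkpoint, and begins an attempt from there. This entry is stamped $t-\lambda^{20}$.
\item A party that did not alarm in a blocking session restarts at its end, without deleting anything.
\end{enumerate}
After $N=\lceil2n/C+n^{3/4}\rceil$ slots, each party outputs the first $n$ bits of the node in its last entry.
\end{framed}

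For the analysis we let the scheme run forever. Stamps never decrease along a record and never exceed creation times. An entry is \emph{agreed} if it lies in the common prefix of the two records. Since entries contain their creation times, an agreed entry was created at a moment when the records were equal.

\subsection{Sessions}

\begin{lemma}\label{lem:slow}
Let $D\ge\lambda_0$. Suppose all entries after $e$ in a record were created within an interval of length $2D$.
\begin{enumerate}
\item If $e$ has scale above $1000D$, they all have scale above $500D$.
\item Otherwise they all have scale at most $2000D$. Those that are agreed have progress at most $O(D^2)$ more than $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restarts and signed entries repeat the preceding checkpoint. Any other entry has scale within a factor $2$ of its predecessor's. If its scale $d$ exceeds $d_0$, it comes from a stage, and was created at least $d/10$ slots after its predecessor. In case 1, there is time for at most one such entry. In case 2, the first has scale at most $2000D$ and later ones have scale at most $20D$. Finally, there are $O(D)$ entries, and the progress gained just after an agreed entry of scale $d$ is at most $d+\lambda_0$.
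\end{proof}

Suppose the records are equal when a session starts, and the session is ignored or is not blocking. By Lemma~\ref{lem:slow}, the parties stay within the stages of one message throughout the session, at scales above $\lambda$. If they take part, the listener is the prover. So the session does not affect the attempt unless someone alarms.

A session \emph{malfunctions} if both parties take part and one of two things happens: their old records are equal and someone alarms, or their old records differ and someone does not alarm.

\begin{lemma}\label{lem:session}
Given any past, a session of level $\lambda$ malfunctions with probability $2^{-\Omega(\log^2\lambda)}$.
\end{lemma}

\begin{proof}
Except with this probability, every transmitted session string is heard, and no party hears a string it is listening for that was not transmitted. If the old records are equal, the roles are complementary and nobody alarms. Suppose they differ. Two provers hear each other's beacons. Two checkers both miss their tags. With one of each, the checker misses her tag and the prover hears her siren.
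\end{proof}

\subsection{The Cost of Failures}

A \emph{cycle} begins whenever both parties start an attempt with equal records. We say its attempt \emph{ends} at the first of these events:
\begin{enumerate}
\item[(a)] both parties complete the message with equal records;
\item[(b)] a blocking session starts;
\item[(c)] someone alarms;
\item[(d)] the records become different.
\end{enumerate}
In case (a) the cycle is \emph{successful}, and the next one begins immediately. Otherwise the cycle lasts until both parties restart with equal records.

Let $e$ be the last agreed entry when the attempt ends, and let $\sigma$ be its scale. The \emph{damage} of a successful cycle is $X=0$. For any other cycle it is
\[ X=\lambda_0+\sigma+(\text{time from the end of the attempt to the end of the cycle})+(\text{progress lost})_+, \]
where the loss is measured from $e$ to the checkpoint that starts the next cycle.

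\begin{lemma}\label{lem:repair}
Suppose an attempt ends unsuccessfully. Let $t_1$ be the time it ends or, if a session is then in progress, the time that session ends. Let $D$ be the largest of $\lambda_0$, $\sigma$ and the level of that session. Given the history up to $t_1$, we have $\E X^2\le D^{O(1)}$.
\end{lemma}

\begin{proof}
If the cycle ends at $t_1$, apply Lemma~\ref{lem:slow}. Otherwise the records differ from $t_1$ until the cycle ends. During this period, let $t^*$ be the smallest stamp of an entry that is not agreed, and let $\sigma^*$ be the scale of the last agreed entry. Initially $t_1-2D^{20}\le t^*\le t_1$ and $\sigma^*\le1000D^{20}$.

Only a session with $t-\lambda^{20}\le t^*$ can change these values or end the cycle. Call such a session \emph{deep}. In a deep session the parties have the same $e_2$, so either both take part or neither does. If both alarm, the cycle ends. If exactly one alarms, the session has malfunctioned, $t^*$ becomes $t-\lambda^{20}$, and $\sigma^*$ becomes at most $1000\lambda^{20}$. In particular, $t^*$ never increases.

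Let $\Lambda\ge2D$ be a power of two and put $\mu=\Lambda^2$. Let $\mathcal E_\Lambda$ be the event that, among the sessions starting in $(t_1,t_1+\mu^{15}]$,
\begin{itemize}
\item none of level at least $\Lambda$ malfunctions, and
\item one of level $\mu$ starts after $t_1+\mu$.
\end{itemize}
Except with probability $\mu^{15}2^{-\Omega(\sqrt\mu)}$, none of these sessions is longer than $\mu$. In that case at least $\mu^{14}/2$ pieces start between $t_1+\mu$ and $t_1+\mu^{15}$. Each piece has level $\mu$ with probability $\mu^{-10}$. Together with Lemma~\ref{lem:session}, this shows that $\mathcal E_\Lambda$ fails with probability $2^{-\Omega(\log^2\Lambda)}$.

On $\mathcal E_\Lambda$ we have $t^*\ge t_1-2\Lambda^{20}$ and $\sigma^*\le1000\Lambda^{20}$ up to the session of level $\mu$. Suppose the cycle is still running then. That session is deep. It is not ignored, since otherwise Lemma~\ref{lem:slow} would give $\sigma^*>500\mu^{20}$. Its old records differ, since $t^*\le t_1$. So both parties alarm, and the cycle ends.

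Both parties alarm in the session that ends the cycle. Its level $\lambda$ is either below $\Lambda$, or the session did not malfunction and so $t^*<t-\lambda$. Either way $\lambda\le2\mu^{15}$. Lemma~\ref{lem:slow} bounds the lost progress by $O(\lambda^{40})$. Thus $X\le\Lambda^{O(1)}$ on $\mathcal E_\Lambda$, and summing over $\Lambda$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:damage}
For every constant $\delta>0$, we can choose $d_0$ and then $\eps_0$ so that every cycle has $\E X^2\le\delta$, given any history before it.
\end{lemma}

\begin{proof}
In case (d), a session in progress has level at most $\sigma$. By Lemmas~\ref{lem:fail} and~\ref{lem:repair}, this case contributes at most
\[ \eps\,d_0^{O(1)}+\sum_{D=2^id_0}2^{-\Omega(\sqrt D)}D^{O(1)}. \]

For the other cases, let $D\ge\lambda_0$. By Lemma~\ref{lem:scales}, the last entry has scale at most $1000D$ during only $O(D)$ slots of the attempt. Counting the first $D$ slots as well, there are $O(D)$ times $t$ in the attempt at which the last entry stamped before $t-D$ has scale at most $1000D$. So a session of level $\lambda$ would be blocking at only $O(\lambda)$ starting times, and would be ignored at all but $O(\lambda^{20})$ of them.

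Suppose the attempt ends by (b) or (c) in a session of level $\lambda$ that malfunctions. This covers all of (c). Lemma~\ref{lem:slow} gives $\sigma=O(\lambda^{20})$. By Lemmas~\ref{lem:session} and~\ref{lem:repair}, the contribution is at most $\sum_\lambda\lambda^{O(1)}2^{-\Omega(\log^2\lambda)}$.

A blocking session that does not malfunction ends the cycle without deleting anything, so $X=O(\lambda)$. This contributes $\sum_\lambda O(\lambda\cdot\lambda^{-10}\cdot\lambda^2)$. All three sums tend to zero as $d_0$ grows.
\end{proof}

\subsection{Calculating the Rate}

The \emph{gain} of a cycle is the progress of the next cycle's starting checkpoint minus that of its own. Let $S$ be the number of the speaker's slots in stages before its attempt ends, and let $I$ be their total information.

We define two rounding losses. If there is an opening with $|M|>c$, let $Z_1=(d_0-|M|+c)_+$. If the speaker draws $\ell(M)$ in the closing, let $Z_2=\ell(M)-\log(1/w(M))-0.2$, as she computes it. Otherwise these are zero. Now $Z_1\le d_0$ is nonzero with probability at most $1/(100d_0)$, and $Z_2$ has mean zero. So $Z=Z_1+Z_2$ has $|Z|\le d_0+1$ and $\E Z\le0.01$, given the history before the cycle.

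After a restart, the speaker may have to wait one slot for her turn. We count that slot in the length of the preceding, unsuccessful cycle.

\begin{lemma}\label{lem:account}
For an absolute constant $A$, every cycle satisfies
\[ \frac C2\cdot\mathrm{length}-\mathrm{gain}\ \le\ (CS-I)+(Z-0.2+AX). \]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:scales}, the sum of $\log(1+1/d)$ over the stages is at most $0.01$.

Consider a successful cycle whose opening has $o\ge0$ steps. If the message ends in the opening, the length is $2o-1$ and the gain is $o$, which suffices. Otherwise the length is $2(o+S+\ell(M))-1$, because the listener's last slot already belongs to the next cycle. The gain is at least
\[ (o-Z_1)+(I-0.01)+(\ell(M)-0.2-Z_2). \]
So the left side is at most $CS-I+Z+0.21-C/2$, and $C/2\ge0.41$.

In an unsuccessful cycle, the attempt takes $2S+O(\lambda_0)$ slots. Its last agreed entry reflects the information of all but the last two stages, and those have information at most $O(\sigma)$. So the length is $2S+O(X)$ and the gain is at least $I-O(X)$. The term $Z-0.2$ is absorbed because $X\ge\lambda_0$.
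\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
Apply Lemma~\ref{lem:damage} with $\delta=0.1/A$. Since $X\le X^2$, the terms $Z-0.2+AX$ have negative conditional means and second moments $O_{d_0}(1)$. The terms $CS-I$ add up to a martingale with one increment, of bounded variance, for each step of a stage.

At most $N$ cycles begin before time $N$. By Lemma~\ref{lem:scales} an attempt lasts $O(n+\lambda_0)$ slots, so the attempts of these cycles have $O(N)$ steps in total. By~\eqref{eq:max}, with probability $1-o(1)$ each of the two sums over these cycles is at most $N^{2/3}$. Lemma~\ref{lem:account} then shows that the cycle containing slot $N$ ends at a checkpoint with progress at least
\[ CN/2-2N^{2/3}-1>n+2. \]
This is a fresh checkpoint in the dummy part of the protocol.

If that cycle is successful, its starting entry already lies beyond the real transcript. If it is not, it ends by restarting from an agreed entry beyond the real transcript, and that entry was present throughout the cycle. In either case, at time $N$ both records contain a valid checkpoint whose node extends the true transcript. The nodes of later entries extend this node, so both parties output correctly.
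\end{proof}

Theorems~\ref{thm:conv} and~\ref{thm:scheme} together give Theorem~\ref{thm:main}.

\section{Discussion}

The converse uses only that each sent bit depends on the sender's private data and on the symbols received so far. It therefore also holds when both parties have noiseless feedback, provided the schedule stays fixed. The same proof gives the upper bound $(1-\eps)/2$ for the binary erasure channel with $0<\eps<1$. We leave two questions open.
\begin{enumerate}
\item Does the formula hold for all $0<\eps<\frac12$? Our scheme pays for each message with one saved slot, which is worth little when the channel is very noisy. The formula may therefore fail above some noise rate.
\item Can the rate $\frac12(1-h(\eps))$ be reached by a computationally efficient scheme?
\end{enumerate}

\end{document}
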